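\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}

\newcommand{\SC}{\mathcal{SC}}
\newcommand{\LM}{\mathcal{LM}}
\newcommand{\e}{\mathbf e}
\newcommand{\p}{\mathbf p}
\newcommand{\cl}{\mathsf c}
\newcommand{\op}{\mathsf o}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\g}{\mathfrak g}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\LMod}{LMod}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Act}{Act}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Coder}{Coder}
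\DeclareMathOperator{\Free}{Free}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{On the homotopy type of the Swiss-cheese operad}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the 2-colored operads whose spaces split as products of a closed part $Q$ and an open part $O$: they correspond to the morphisms from $O\otimes E_1$ to $Q$. It follows that the Swiss-cheese operad is the only one that can be assembled from $E_{d+1}$ and $E_d$, and that its rational homotopy type is determined by its homology, its open part and one nonzero Massey product. For $d\geq 2$ we deduce an explicit rational model, of dimension $(2k+m)!/(k+1)!$ in arity $(k,m)$. As an application, we prove the higher formality theorem for the $E_{d+1}$-structure that the higher Hochschild complex carries as a center.
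\end{abstract}
\maketitle

\section{Introduction}

We call a 2-colored operad a {\it twisted product} when it consists of a closed part $Q$, an open part $O$, and mixed spaces which split up to homotopy as $Q(k)\times O(m)$; see Definition \ref{D:tw}. The splitting says nothing about the way mixed operations compose. The main example is the Swiss-cheese operad $\SC_{d+1}$ of Voronov \cite{Vor} and Kontsevich \cite{Kon}, whose closed and open parts are the little cubes operads $E_{d+1}$ and $E_d$. This raises two questions. In how many ways can two operads be assembled into a twisted product? Which data single out the Swiss-cheese operad?

For the little cubes, the rational homotopy type is given by the homology operad $\e_d$ \cite{Kon,Tam03,Fre}. The Swiss-cheese operad behaves differently. Hoefel and Livernet \cite{HL} proved that $H_*(\SC_2)$ is Koszul and that the spectral sequence of the stratification degenerates, but they found on its second sheet an operad different from $H_*(\SC_2)$. Livernet \cite{Liv} then showed, by means of a Massey product, that $\SC_{d+1}$ is not formal, and Idrissi and Vieira \cite{IV} extended this to Voronov's version. Two models of the homotopy type are available in characteristic zero. Willwacher's \cite{Wil} is made of infinite dimensional graph complexes over $\mathbb R$, with a differential given by configuration space integrals. Idrissi's \cite{Idr} concerns $d=1$ and depends on a Drinfeld associator.

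We answer both questions, and we obtain from the answer a finite dimensional substitute for formality. Write $\otimes$ for the derived Boardman--Vogt tensor product, and call an operad {\it reduced} if it is contractible in arities $0$ and $1$.

\begin{main}\label{T:A}
The $\infty$-category of twisted products is equivalent to the $\infty$-category of triples $(O,Q,\varphi)$, where $O$ and $Q$ are reduced operads and $\varphi:O\otimes E_1\to Q$ is a morphism.
\end{main}

In a twisted product $P$, the operations with $k$ inputs and open output form a $k$-dimensional cube, indexed by the colors of the inputs. The cube for $k=2$ yields a Massey product $\lambda_P:\widetilde H_{*-1}(O(2))\to H_*(Q(2))$, a variant of Livernet's.

\begin{main}\label{T:B}
Let $d\geq 1$.
\begin{enumerate}[\rm (i)]
\item For a twisted product $P$ of $Q$ by $E_d$, the following are equivalent:
\begin{enumerate}[\rm (a)]
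\item $P\simeq\SC_{d+1}$;
\item $Q\simeq E_{d+1}$;
\item the $k$-cube of $P$ is homotopy cocartesian for every $k\geq 2$.
\end{enumerate}
If $d\geq 2$, they are also equivalent to:
\begin{enumerate}[\rm (a)]
\item[\rm (d)] the spaces $Q(k)$ are simply connected, $H_*(Q;\ZZ)\cong H_*(E_{d+1};\ZZ)$ as operads, and for each prime $p$ the cohomology $H^*(Q(p)_{hC_p};\FF_p)$ is bounded.
\end{enumerate}
\item Let $P$ be a twisted product of rational homotopy types, whose open part is that of $E_d$ and whose closed part has homology $\e_{d+1}$. Then $P$ is the rational homotopy type of $\SC_{d+1}$ if and only if $\lambda_P\neq 0$.
\end{enumerate}
\end{main}

The last condition in (d) holds when $Q(p)$ is a finite dimensional free $C_p$-complex. Part (ii) says that, once the open part is fixed, the first obstruction to formality determines all the others. It therefore suffices to write down one algebraic operad with the right homology and with $\lambda\neq0$.

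For a dg $\e_d$-algebra $B$, let $\Pol(B)$ be the dg $\e_{d+1}$-algebra of its shifted polyvector fields. Let $\p_d$ be the dg operad whose algebras consist of an $\e_{d+1}$-algebra $A$, an $\e_d$-algebra $B$ and a strict morphism $A\to\Pol(B)$. It is a Hopf operad, that is, an operad in cocommutative dg coalgebras.

\begin{main}\label{T:C}
For $d\geq 2$, the Hopf operad $\p_d$ is a model for the rational homotopy type of $\SC_{d+1}$. In particular, the dg operads $C_*(\SC_{d+1};\QQ)$ and $\p_d$ are quasi-isomorphic. The component of $\p_d$ with $k$ closed inputs, $m$ open inputs and open output has dimension $(2k+m)!/(k+1)!$.
\end{main}

Kontsevich introduced $\SC_{d+1}$ in order to characterize the Hochschild complex of an $E_d$-algebra $B$ as its {\it center}, the universal $E_{d+1}$-algebra acting on $B$. This characterization was established by Thomas \cite{Tho} and Lurie \cite{HA}. Theorem \ref{T:C} allows us to compute the center.

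\begin{main}\label{T:D}
Let $d\geq2$, and let $B$ be a dg $\e_d$-algebra over a field of characteristic zero, whose underlying commutative algebra is cofibrant or smooth. Under the equivalence of Theorem \ref{T:C}, the center of $B$ is equivalent to $\Pol(B)$ as an $E_{d+1}$-algebra. In particular, the $E_d$-center of a smooth commutative algebra is a formal $E_{d+1}$-algebra.
\end{main}

Several earlier results are close to these. Turchin \cite{Tur} proved that a map between Swiss-cheese operads is determined by its open part, and Carmona and \v Svraka \cite{CS} proved a derived additivity theorem for Swiss-cheese operads. Corollary \ref{C:add} recovers the first result and a case of the second. Theorem \ref{T:B}(ii) is a counterpart, for a non-formal operad, of the intrinsic formality theorem of Fresse and Willwacher \cite{FW}.

Morphisms $A\to\Pol(B)$ are the coisotropic structures of Safronov \cite{Saf17}. Melani and Safronov \cite{MS} encode a derived version of them by a larger operad, and Safronov's additivity theorem \cite{Saf18}, together with formality, relates its algebras to Swiss-cheese algebras. Theorem \ref{T:C} shows that the strict, finite dimensional operad is enough, and that it gives the rational homotopy type and not only the chains. Finally, higher formality was proved by To\"en \cite{Toe} for the underlying Lie algebras, and by Calaque and Willwacher \cite{CW} for an algebraically defined $\e_{d+1}$-structure due to Tamarkin \cite{Tam00}. To our knowledge it had not been proved for the $E_{d+1}$-structure of the center.

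\medskip
Section 2 fixes the conventions and recalls the results that we use. Section 3 classifies twisted products, and Section 4 deduces the rigidity of $\SC_{d+1}$. In Section 5 we compute the homology of $\p_d$ and prove Theorem \ref{T:C}. Section 6 deals with the center.

\section{Preliminaries}

\subsection{On chain complexes and rational homotopy types}\label{S:dg}
Complexes are lower graded, and $s$ raises degrees by one. The cofree conilpotent cocommutative coalgebra on $W$ is $\Sym^c(W)=\bigoplus_{j\geq0}\Sym^j(W)$. Projection to $W$ identifies its coderivations with $\Hom(\Sym^c(W),W)$. Coderivations are not required to vanish on $1$.

For a dg Lie algebra $\g$, we write $C(\g)=\Sym^c(s\g)$ for the Chevalley--Eilenberg coalgebra. Suppose that $\g$ is free as a graded Lie algebra and has a positive weight grading with finite dimensional components. Then the projection
\begin{equation}\label{E:quillen}
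\pi:C(\g)\longrightarrow s(\g/[\g,\g])
\end{equation}
is a quasi-isomorphism in each positive weight \cite[Appendix B]{Qui}.

Let $\cS$ be the $\infty$-category of spaces, and let $\cR$ be the opposite of the $\infty$-category of commutative dg algebras over $\QQ$. We call the objects of $\cR$ {\it rational homotopy types}. Products in $\cR$ are tensor products, and the homology of an object is the dual of the cohomology of the algebra. Sullivan's polynomial forms define a functor $\cS\to\cR$, written $X\mapsto X_\QQ$, with a right adjoint $|-|$. The functor $X\mapsto X_\QQ$ preserves finite products of spaces with finite dimensional rational homology. A finite dimensional cocommutative dg coalgebra defines an object of $\cR$ through its dual.

\subsection{On operads and 2-colored operads}\label{S:operads}
Operads have operations of arity $0$. An operad with a given set of colors, in an $\infty$-category with finite products, is a product preserving functor on the algebraic theory of such operads. In $\cS$ this gives the usual homotopy theory of topological operads with these colors \cite{Ber}, or equivalently that of $\infty$-operads with an essentially surjective map from the set of colors \cite{CH}. Operads are in $\cS$ unless otherwise stated. All mapping spaces, fibers and colimits are taken in the homotopy sense.

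If the spaces of $P$ have finite dimensional rational homology, then $P_\QQ$ is an operad in $\cR$, and morphisms $P_\QQ\to M$ correspond to morphisms $P\to|M|$. A finite dimensional Hopf operad $M$ is a {\it model} for $P$ if $P_\QQ\simeq M$. Dualizing and rectifying \cite{Hin} then gives a zigzag of quasi-isomorphisms of dg operads between $C_*(P;\QQ)$ and $M$.

The tensor product is characterized by $\Alg_{O\otimes O'}(P)\simeq\Alg_O(\Alg_{O'}(P))$. If $\cV$ is a symmetric monoidal $\infty$-category, so is $\Alg_{O'}(\cV)$, under the pointwise tensor product \cite[\S3.2.4]{HA}. We write $\LM$ for the 2-colored operad which governs an associative algebra and a left module. It contains $E_1$ in the algebra color.

For $d\geq2$, the operad $H_*(E_d;\ZZ)$ is generated by a unit, a commutative product and a bracket of degree $d-1$. Its component $H_{j(d-1)}(E_d(k);\ZZ)$ is a free abelian group. It splits equivariantly as a sum indexed by the partitions of $\{1,\dots,k\}$ into $k-j$ blocks, and there is no other homology \cite{Coh}. We write $\e_d=H_*(E_d;\QQ)$. We use the following three results.

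\begin{thm}[Dunn \cite{Dun}, Lurie {\cite[5.1.2.2]{HA}}]\label{T:dunn}
One has $E_d\otimes E_1\simeq E_{d+1}$.
\end{thm}

\begin{thm}[Horel, Krannich and Kupers \cite{HKK}]\label{T:hkk}
Every endomorphism of $E_d$ is an equivalence.
\end{thm}

\begin{thm}[Tamarkin \cite{Tam03}, Fresse {\cite[Chapter II.14]{Fre}}]\label{T:formal}
The Hopf operad $\e_2$ is a model for $E_2$.
\end{thm}

\subsection{On twisted products}
The two colors are $\cl$ (closed) and $\op$ (open), and morphisms of 2-colored operads preserve them. For such an operad $P$ we put
$$Q(k)=P(\cl^k;\cl),\qquad P(k,m)=P(\cl^k,\op^m;\op),\qquad O(m)=P(0,m).$$

\begin{defn}\label{D:tw}
A 2-colored operad $P$, in $\cS$ or in $\cR$, is a {\sl twisted product of $Q$ by $O$} if $Q$ and $O$ are reduced, there is no operation with an open input and closed output, and there is a point $\alpha$ of $P(1,1)$ such that
$$Q(k)\times O(m)\longrightarrow P(k,m),\qquad (q,\mu)\longmapsto\alpha(q,\mu),$$
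is an equivalence for all $k,m\geq0$.
\end{defn}

In a twisted product, $P(1,1)$ and $P(1,0)$ are contractible. Let $f$ be a point of $P(1,0)$. The case $m=0$ says that composition with $f$ is an equivalence $Q(k)\to P(k,0)$. Inserting the operations of arity $0$ forgets inputs. This gives a map
\begin{equation}\label{E:forget}
P(k,m)\longrightarrow P(k,0)\times O(m),
\end{equation}
which takes $\alpha(q,\mu)$ to $(f\circ q,\mu)$ up to homotopy, and is therefore an equivalence. A morphism of twisted products is an equivalence as soon as it is one on the closed and open parts.

For $T\subset\{1,\dots,k\}$, let $P_T(k)$ be the space of operations with open output whose inputs in $T$ are open and whose other inputs are closed. For $T'\subset T$, composition gives a map
$$P_T(k)\times P(1,0)^T\longrightarrow P_{T'}(k)\times P(1,0)^{T'}.$$
Dropping the contractible factors, we obtain the {\it $k$-cube} $T\mapsto P_T(k)$. It is natural in $P$, and its final vertex is $P(k,0)\simeq Q(k)$.

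For $k=2$ the two middle vertices are contractible, so the square defines a natural map
$$\lambda_P:\widetilde H_{*-1}(O(2))\longrightarrow H_*(Q(2)).$$
On chains, if $\beta$ is a reduced cycle and $\eta_i$ bounds $\beta\circ_if$, then $\lambda_P[\beta]$ is the class of $\eta_1\circ_2f-\eta_2\circ_1f$. When the square is cocartesian on chains, $\lambda_P$ is an isomorphism onto $\widetilde H_*(Q(2))$.

\subsection{The Swiss-cheese operad}
We use the cubical version. The closed part of $\SC_{d+1}$ is the operad $E_{d+1}$ of little cubes in $[0,1]^{d+1}$. The space $\SC_{d+1}(k,m)\subset E_{d+1}(k+m)$ consists of the configurations whose last $m$ cubes rest on the floor $[0,1]^d\times\{0\}$. Projection to the floor is an equivalence from the open part to $E_d$. The operads studied in \cite{HL} are obtained, up to equivalence, by taking $d=1$ and discarding some components.

Taking the centers of the closed cubes and of the bottom faces of the open cubes identifies $\SC_{d+1}(k,m)$, up to homotopy, with the product of the configuration spaces of $k$ points in $\mathbb R^{d+1}$ and of $m$ points in $\mathbb R^d$ \cite{Vor}. Hence $\SC_{d+1}$ is a twisted product of $E_{d+1}$ by $E_d$, where $\alpha$ places a closed cube above an open one.

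Any operad in $\cR$ with the homology operad of $\SC_{d+1}$ is therefore a twisted product. By Whitehead's theorem, so is any operad whose nonempty spaces are simply connected and whose integral homology operad is that of $\SC_{d+1}$.

\begin{lem}\label{L:cube}
For $k\geq1$, the $k$-cube of $\SC_{d+1}$ is cocartesian.
\end{lem}

\begin{proof}
Take for $f$ the whole cube. Let $X_i\subset E_{d+1}(k)$ be the subspace where the $i$-th cube rests on the floor. The $k$-cube is then the diagram of inclusions $T\mapsto\bigcap_{i\in T}X_i$. The $X_i$ are closed semialgebraic subsets of a locally compact semialgebraic set, so they are subcomplexes of a triangulation. The homotopy colimit over $T\neq\emptyset$ is thus $\bigcup_iX_i$. Translating a configuration downwards until a cube reaches the floor is a deformation retraction of $E_{d+1}(k)$ onto this union.
\end{proof}

\section{The classification of twisted products}

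This section proves Theorem \ref{T:A}. We first show that, in a twisted product, the closed color acts on the open color in a unique way. We then build a twisted product from any morphism $O\otimes E_1\to Q$.

\subsection{The closed color acts on the open color}
Let $\cC$ be a monoidal $\infty$-category and let $\cM$ be left tensored over $\cC$. Write $\LMod(\cM)$ for the $\infty$-category of pairs formed by an algebra in $\cC$ and a module over it in $\cM$. For $M\in\cM$, let $\Act(M)$ be the fiber of $\LMod(\cM)\to\cM$ over $M$. We recall four facts from \cite{HA}.
\begin{enumerate}[(L1)]
\item The functor $\LMod(\cM)\to\Alg(\cC)$ is a cartesian fibration, and a morphism is cartesian if and only if its image in $\cM$ is an equivalence (4.2.3.2). Hence $\Act(M)\to\Alg(\cC)$ is a right fibration.
\item The pairs $(X,\,X\otimes M\to M)$ with $X\in\cC$ form a monoidal $\infty$-category $\cC[M]$, right fibered over $\cC$, and $\Act(M)\simeq\Alg(\cC[M])$ (4.7.1.34). The construction is natural for $\cC$-linear functors.
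\item A final object of a monoidal $\infty$-category has an essentially unique algebra structure, and it is then a final algebra (3.2.2.5).
\item A monoidal functor $\cD\to\cD'$ inducing an equivalence $\cD_{\one/}\to\cD'_{\one/}$ induces an equivalence $\Alg(\cD)\to\Alg(\cD')$. Indeed, it induces an equivalence of unitalizations, and $E_1$ is unital (\S2.3.1).
\end{enumerate}

For a reduced operad $O'$, we regard the algebra color of $O'\otimes\LM$ as closed and the module color as open.

\begin{prop}\label{P:unique}
Let $P$ be a twisted product of $Q$ by $O$. For every reduced operad $O'$, restriction to the open color is an equivalence
$$\Map(O'\otimes\LM,P)\longrightarrow\Map(O',O).$$
\end{prop}

\begin{proof}
Let $\widetilde O$ be the full suboperad of $\Alg_{\LM}(P)$ on the objects whose algebra is $\cl$ and whose module is $\op$. The source is $\Map(O',\widetilde O)$. We must show that the forgetful morphism $\widetilde O\to O$ is an equivalence.

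Let $\cE$ be the symmetric monoidal envelope of $P$. It contains $P$ as a full suboperad \cite[\S2.2.4]{HA}, and its unit $\one$ is initial. Let $\cC\subset\cE$ be the full monoidal subcategory on the powers $\cl^k$, and regard $\cE$ as left tensored over $\cC$. Then $\widetilde O$ is a full suboperad of the symmetric monoidal $\infty$-category $\LMod(\cE)$.

\smallskip\noindent{\it Objects.}
Composition with $\alpha$ is an equivalence
$$\Map(\cl^k,\cl)=Q(k)\longrightarrow P(k,1)=\Map(\cl^k\otimes\op,\op).$$
This says that $(\cl,\alpha)$ is final in $\cC[\op]$. Since $P(1,1)$ is contractible, every object of $\cC[\op]$ over $\cl$ is final. By (L2) and (L3), the operad $\widetilde O$ has an essentially unique object $Z$, and $Z$ is final in $\Act(\op)$.

\smallskip\noindent{\it Operations.}
Let $N=(A,\op^m)$ be an object of $\Act(\op^m)$, and let $\mu\in O(m)=\Map(\op^m,\op)$. We claim that the fiber $\Phi$ of $\Map(N,Z)\to O(m)$ over $\mu$ is contractible. Applied to $N=Z^{\otimes m}$, this gives $\widetilde O(m)\simeq O(m)$ and ends the proof.

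By (L1), $\Phi$ is the space of pairs formed by an algebra map $g:A\to\cl$ and an $A$-linear lift $N\to g^*Z$ of $\mu$. Since $Z$ is final in $\Act(\op)$, the map $g\mapsto g^*Z$ is an equivalence from the space of algebra maps $A\to\cl$ to the space of $A$-module structures on $\op$. Thus $\Phi$ is the space of $A$-module structures on $\op$ together with an $A$-linear structure on $\mu$. Regard $\mu$ as an object of the arrow category of $\cE$, which is left tensored over $\cC$. We have shown that $\Phi$ is the fiber over $N$ of the source functor
$$\Act(\mu)\longrightarrow\Act(\op^m).$$

By (L2) and (L4), it is now enough to show that $\cC[\mu]_{\one/}\to\cC[\op^m]_{\one/}$ is an equivalence. Both sides are right fibrations over $\cC_{\one/}\simeq\cC$, so we compare their fibers over $X=\cl^k$. For a morphism $u:M\to M'$, write $\Map(X\otimes M,M')_u$ for the fiber over $u$ of the restriction along $\one\to X$. The map of fibers is the first projection
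$$\Map(X\otimes\op^m,\op^m)_{\rm id}\times_{\Map(X\otimes\op^m,\op)_\mu}\Map(X\otimes\op,\op)_{\rm id}\longrightarrow\Map(X\otimes\op^m,\op^m)_{\rm id}.$$
It is a base change of precomposition with $\mu$,
$$\Map(X\otimes\op,\op)_{\rm id}\longrightarrow\Map(X\otimes\op^m,\op)_\mu .$$
This last map commutes with forgetting the open inputs. By \eqref{E:forget}, forgetting the open inputs identifies both its source and its target with $P(k,0)$. It is therefore an equivalence.
\end{proof}

In particular, the identity of $O$ extends uniquely to a morphism $O\otimes\LM\to P$. We denote its closed part by
$$\varphi_P:O\otimes E_1\longrightarrow Q.$$

\subsection{The operad $P_\varphi$ is a twisted product}
Let $O$ and $Q$ be reduced operads, and let $\varphi:O\otimes E_1\to Q$ be a morphism. Form the pushout of $\infty$-operads
$$P_\varphi=(O\otimes\LM)\sqcup_{O\otimes E_1}Q.$$
The structure maps land in the full suboperad on the closed and open colors. By the universal property, every color of $P_\varphi$ is equivalent to one of these two. The action map of $\LM$ gives a point $\alpha\in P_\varphi(1,1)$.

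\begin{lem}\label{L:free}
Let $\cV$ be a symmetric monoidal $\infty$-category. The restriction
$$\Alg_{P_\varphi}(\cV)\longrightarrow\Alg_Q(\cV)\times\Alg_O(\cV)$$
has a left adjoint $F$. The closed part of $F(A,M)$ is $A$, and $\alpha$ induces an equivalence of $O$-algebras from $A\otimes M$ to its open part.
\end{lem}

\begin{proof}
The forgetful functor $\LMod(\cV)\to\Alg(\cV)\times\cV$ is symmetric monoidal. Its left adjoint is the free module functor $(A,M)\mapsto(A,A\otimes M)$ \cite[\S4.2.4]{HA}. The unit is the identity on $A$, so the adjunction is relative to $\Alg(\cV)$. The oplax monoidal structure of the left adjoint consists of the canonical maps
$$(A\otimes A')\otimes(M\otimes M')\to(A\otimes M)\otimes(A'\otimes M')\qquad\text{and}\qquad\one\otimes\one\to\one.$$
These are equivalences. The adjunction is thus symmetric monoidal, and it lifts to $O$-algebras \cite[\S7.3.2]{HA}:
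$$\Alg_{O\otimes E_1}(\cV)\times\Alg_O(\cV)\rightleftarrows\Alg_{O\otimes\LM}(\cV).$$
This adjunction is relative to $\Alg_{O\otimes E_1}(\cV)$. Its base change along $\varphi^*:\Alg_Q(\cV)\to\Alg_{O\otimes E_1}(\cV)$ is again an adjunction \cite[7.3.2.5]{HA}, and it is the one we want. Finally, an $O\otimes\LM$-algebra is a left module in $\Alg_O(\cV)$, so $\alpha$ acts by a map of $O$-algebras.
\end{proof}

\begin{prop}\label{P:exist}
The operad $P_\varphi$ is a twisted product of $Q$ by $O$.
\end{prop}

\begin{proof}
Take for $\cV$ the $\infty$-category of symmetric sequences of spaces in two variables, with the Day convolution. Let $X$ and $V$ be a point placed in biarity $(1,0)$ and $(0,1)$ respectively. The free $P_\varphi$-algebra on the pair $(X,V)$ has, in a color $x$, the value
$$(k,m)\longmapsto P_\varphi(\cl^k,\op^m;x)$$
\cite[\S3.1.3]{HA}. This free algebra is also $F(A,M)$, with $A=\Free_Q(X)$ and $M=\Free_O(V)$.

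The sequence $A$ is $Q(k)$ in biarity $(k,0)$ and is empty elsewhere. Likewise $M$ is $O(m)$ in biarity $(0,m)$ and is empty elsewhere. By Lemma \ref{L:free}, the operations with closed output are those of $Q$, and $\alpha$ induces an equivalence from $(A\otimes M)(k,m)=Q(k)\times O(m)$ to $P_\varphi(k,m)$. For $k=0$, the unit axiom in $\LM$ identifies this equivalence with the structure map $O(m)\to P_\varphi(0,m)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:A}]
By Proposition \ref{P:exist}, $(O,Q,\varphi)\mapsto P_\varphi$ is a functor to twisted products. For a second triple $(O',Q',\varphi')$, one has
$$\Map(P_\varphi,P_{\varphi'})\simeq\Map(O\otimes\LM,P_{\varphi'})\times_{\Map(O\otimes E_1,Q')}\Map(Q,Q').$$
The map $\Map(O,O')\to\Map(O\otimes\LM,P_{\varphi'})$ induced by $g\mapsto g\otimes\LM$ is a section of the equivalence of Proposition \ref{P:unique}. It is therefore an equivalence, and the right hand side is the space of morphisms of triples. So the functor is fully faithful.

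If $P$ is a twisted product, the morphism $O\otimes\LM\to P$ and the inclusion of $Q$ define a morphism $P_{\varphi_P}\to P$. It is the identity on $Q$ and on $O$, hence an equivalence.
\end{proof}

\section{The rigidity of the operad $\SC_{d+1}$}

We now specialize to $O=E_d$ and prove Theorem \ref{T:B}, first for spaces and then for rational homotopy types.

\subsection{The operad $\SC_{d+1}$ is rigid}

\begin{cor}\label{C:add}
Every twisted product of $E_{d+1}$ by $E_d$ is equivalent to $E_d\otimes\LM$. In particular, $E_d\otimes\LM\simeq\SC_{d+1}$. For any twisted product $P$ of $Q$ by $O$, the restriction $\Map(\SC_{d+1},P)\to\Map(E_d,O)$ is an equivalence.
\end{cor}

\begin{proof}
Any morphism $\varphi:E_d\otimes E_1\to E_{d+1}$ is an equivalence, by Theorems \ref{T:dunn} and \ref{T:hkk}. Hence so is its cobase change $E_d\otimes\LM\to P_\varphi$, and Theorem \ref{T:A} gives the first claim. The last claim is Proposition \ref{P:unique}.
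\end{proof}

The next lemma adapts the argument behind Theorem \ref{T:hkk}.

\begin{lem}\label{L:degree}
Let $Q$ be an operad with $H_*(Q;\ZZ)\cong H_*(E_{d+1};\ZZ)$, and such that $H^*(Q(p)_{hC_p};\FF_p)$ is bounded for each prime $p$. Then every morphism $\varphi:E_{d+1}\to Q$ is an isomorphism on integral homology.
\end{lem}

\begin{proof}
Regard $\varphi_*$ as an endomorphism of $H_*(E_{d+1};\ZZ)$. It preserves the product up to sign and multiplies the bracket by an integer $D$. It therefore acts by $\pm D^j$ in degree $jd$. Suppose that a prime $p$ divides $D$, and put $t=(p-1)d$.

Let $X$ be $Q(p)$ or $E_{d+1}(p)$, and consider the spectral sequence
$$H^i(C_p;H^j(X;\FF_p))\Longrightarrow H^{i+j}(X_{hC_p};\FF_p).$$
The group $C_p$ permutes freely the partitions of $\{1,\dots,p\}$ other than the two trivial ones. Hence $H^j(X;\FF_p)$ is a free $\FF_p[C_p]$-module for $0<j<t$, and it vanishes for $j>t$. For $N>t+1$, the only differential which can hit the generator $z$ of $H^N(C_p;\FF_p)$ is thus $d_{t+1}$. In particular, $z$ is nonzero on the sheet $t+1$ of both spectral sequences.

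For $X=Q(p)$ and $N$ large, $z$ does not survive, so $z=d_{t+1}y$ for some $y$ in row $t$. But $\varphi^*$ vanishes on that row, since it acts on $H^t(-;\FF_p)$ by $\pm D^{p-1}$. For $X=E_{d+1}(p)$ we get $z=d_{t+1}\varphi^*y=0$ on the sheet $t+1$, a contradiction. Hence $D=\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:B}(i)]
Condition (a) implies (b), and it implies (c) by Lemma \ref{L:cube}. For $d\geq2$ it implies (d), because the configuration spaces of $\mathbb R^{d+1}$ are simply connected manifolds with a free action of the symmetric group. Corollary \ref{C:add} shows that (b) implies (a). It also provides a morphism $u:\SC_{d+1}\to P$ which is an equivalence on open parts.

Assume (d). By Lemma \ref{L:degree} and Whitehead's theorem, $u$ is an equivalence on closed parts, hence an equivalence.

Assume (c), and suppose that $u$ is an equivalence on closed parts in arities less than $k$, where $k\geq2$. Then it is an equivalence at each vertex $T\neq\emptyset$ of the $k$-cube. Both cubes are cocartesian, so $u$ is an equivalence at the final vertex, that is, on closed parts in arity $k$. We conclude by induction.
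\end{proof}

\subsection{On the rational homotopy type}

\begin{proof}[Proof of Theorem \ref{T:B}(ii)]
The condition $\lambda_P\neq0$ is necessary by Lemma \ref{L:cube}. Conversely, assume that it holds.

The functor $|-|$ preserves products, so $|P|$ is a twisted product of $|Q|$ by $|O|$. The given equivalence $(E_d)_\QQ\to O$ is adjoint to a morphism $E_d\to|O|$. By Corollary \ref{C:add}, this extends to a morphism $\SC_{d+1}\to|P|$. Its adjoint
$$u:(\SC_{d+1})_\QQ\longrightarrow P$$
is a morphism of twisted products in $\cR$, and it is an equivalence on open parts.

On the homology of the closed parts, $u$ induces an endomorphism of the operad $\e_{d+1}$ which is bijective in degree $0$. The spaces $\widetilde H_{d-1}(O(2))$ and $H_d(Q(2))$ have dimension one, and $u_*\lambda_{\SC_{d+1}}=\lambda_Pu_*\neq0$. Hence $u_*$ sends the bracket to a nonzero multiple of the bracket. Its image contains the generators of $\e_{d+1}$, so it is surjective. It is then bijective, since each $\e_{d+1}(k)$ is finite dimensional. Thus $u$ is an equivalence on closed parts, hence an equivalence.
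\end{proof}

The condition on $\lambda_P$ cannot be omitted: the Hopf operad $H_*(\SC_{d+1};\QQ)$ with zero differential satisfies the other hypotheses and has $\lambda=0$.

The hypothesis on the open part often follows from its homology. For $d=1$, a Hopf operad with homology in degree $0$ is determined by that homology. Thus {\it the rational homotopy type of $\SC_2$ is the only operad in $\cR$ with the homology Hopf operad of $\SC_2$ and with $\lambda\neq0$}. For $d\geq3$ not divisible by $4$, the hypothesis holds by \cite{FW} for any open part with homology $\e_d$ that comes from a simply connected topological operad equal to a point in arities $0$ and $1$.

\section{The finite model $\p_d$}

In this section $d\geq2$. We define the operad $\p_d$, compute its homology, and check that Theorem \ref{T:B}(ii) applies to it.

\subsection{Description of the operad $\p_d$}
Let $B$ be a dg $\e_d$-algebra. Then $s^{d-1}B$ is a dg Lie algebra, and $C(s^{d-1}B)=\Sym^c(s^dB)$. Let
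$$\Pol(B)\subset\Hom(\Sym^c(s^dB),B)$$
be the space of maps which are derivations of $B$ in each argument. In terms of K\"ahler differentials,
$$\Pol(B)=\prod_{j\geq0}\Hom_B(\Sym_B^j(s^d\Omega_B),B).$$
Its product is the convolution product. Its bracket and its differential are those for which $s^d\Pol(B)$ is a dg Lie subalgebra of $\Coder(C(s^{d-1}B))$. This is the usual dg $\e_{d+1}$-algebra of polyvector fields, with the Schouten bracket and the Poisson differential; see \cite{Saf17}.

\begin{defn}
The dg operad $\p_d$ is generated by $\e_{d+1}$ in the closed color, by $\e_d$ in the open color, and by operations $f_j\in\p_d(1,j)$ of degree $jd$, for $j\geq0$. Its relations and its differential express that $a\mapsto(f_j(a;-))_{j\geq0}$ is a morphism of unital dg $\e_{d+1}$-algebras $A\to\Pol(B)$.
\end{defn}

Explicitly, $f_j(a;b_1,\dots,b_j)$ is graded symmetric in the $s^db_i$, and is a derivation in each $b_i$. One has $f_0(1)=1$ and $f_j(1;-)=0$ for $j>0$. With the signs dictated by the definition, and with sums over the decompositions $I\sqcup J=\{1,\dots,j\}$ in the first two lines,
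\begin{align*}
f_j(aa';b)&=\sum\pm f_{|I|}(a;b_I)\,f_{|J|}(a';b_J),\\
f_j([a,a'];b)&=\sum\pm f_{|J|+1}\big(a;f_{|I|}(a';b_I),b_J\big)\pm f_{|J|+1}\big(a';f_{|I|}(a;b_I),b_J\big),\\
(\partial f_j)(a;b)&=\sum_i\pm\{b_i,f_{j-1}(a;\dots\widehat{b_i}\dots)\}+\sum_{i<l}\pm f_{j-1}(a;\{b_i,b_l\},\dots\widehat{b_i}\dots\widehat{b_l}\dots).
\end{align*}
Here $[\,,]$ and $\{\,,\}$ are the brackets of $A$ and $B$.

The operations $f_0$ and $f_1$ are analogous to the two mixed generators of the Koszul dual operad in \cite{HL}, and the formulas for $\partial f_1$ and $f_0([a,a'])$ have the same shape there. However, the unary generator of \cite{HL} vanishes on products, whereas $f_0$ is multiplicative.

\begin{lem}
The operad $\p_d$ is a Hopf operad. Its coproduct extends those of $\e_{d+1}$ and $\e_d$, and $f_0$ is group-like.
\end{lem}

\begin{proof}
Let $(A,B)$ and $(A',B')$ be $\p_d$-algebras. Extension of scalars maps $\Pol(B)$ and $\Pol(B')$ to $\Pol(B\otimes B')$, and the bracket of the two images is zero. The Poisson bivector of $B\otimes B'$ is the sum of those of $B$ and $B'$. Multiplication therefore gives a morphism of dg $\e_{d+1}$-algebras $\Pol(B)\otimes\Pol(B')\to\Pol(B\otimes B')$. So $(A\otimes A',B\otimes B')$ is a $\p_d$-algebra. The operation $f_j$ acts on it through
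$$\Delta f_j=\sum_{I\sqcup J}\pm\Big(f_{|I|}(a;b_I)\prod_{i\in J}b_i\Big)\otimes\Big(f_{|J|}(a;b_J)\prod_{i\in I}b_i\Big).$$
The aritywise tensor product $\p_d\otimes\p_d$ acts faithfully on tensor products of free algebras. Hence this formula defines a morphism of dg operads $\Delta:\p_d\to\p_d\otimes\p_d$. It is coassociative and cocommutative on generators. The algebra $(\QQ,\QQ)$ gives the counit.
\end{proof}

\subsection{On the homology of $\p_d$}
Let $X$ and $V$ be finite dimensional graded vector spaces, and put $Y=s^dX$ and $U=s^{d-1}V$. Consider the dg Lie algebras $\mathfrak h$ equipped with a chain map $Y\to\Coder(C(\mathfrak h))$. We write $y\cdot c$ for the resulting action on $C(\mathfrak h)$. A coderivation is determined by its projection to $s\mathfrak h$. Such an object is therefore a Lie algebra with additional symmetric operations of all arities $j\geq0$, indexed by $Y$. These operations satisfy no relation, and the chain map condition prescribes their differentials.

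Let $\g$ be the free such object on $U$. As a graded Lie algebra, it is freely generated by $U$ and by the values of the additional operations:
\begin{equation}\label{E:rec}
\g=\Lie(\mathfrak n),\qquad s\mathfrak n=sU\oplus\big(Y\otimes C(\g)\big).
\end{equation}
This describes $\g$ by recursion on the number of factors $Y$. The algebra $\g$ is bigraded by the numbers of factors $Y$ and $U$, and it is finite dimensional in each bidegree. We call the sum of these two numbers the weight.

\begin{lem}\label{L:freep}
The free $\p_d$-algebra on $(X,V)$ is $\big(\e_{d+1}(X),\Sym(s^{1-d}\g)\big)$. Consequently, $\p_d$ has closed part $\e_{d+1}$ and open part $\e_d$, and
$$\dim\p_d(k,m)=\frac{(2k+m)!}{(k+1)!}.$$
\end{lem}

\begin{proof}
Put $L=s^{1-d}\g$ and $B=\Sym(L)$. The differential, the bracket and the additional operations of $L$ extend uniquely to multiderivations of $B$. The identities they have to satisfy are equalities between multiderivations, and they hold on $L$. We obtain a dg $\e_d$-algebra $B$ with a chain map $X\to\Pol(B)$, that is, a $\p_d$-algebra $(\e_{d+1}(X),B)$.

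Let $(A',B')$ be a $\p_d$-algebra with chain maps $X\to A'$ and $V\to B'$. These extend uniquely to a morphism $\e_{d+1}(X)\to A'$ and to a morphism $L\to B'$ which respects the bracket and the operations $f_j(x;-)$ for $x\in X$. By the Leibniz rule, the multiplicative extension $B\to B'$ respects them too. It then respects $f_j(a;-)$ for all $a$, by the formulas for $f_j(aa';-)$ and $f_j([a,a'];-)$. This proves the first claim. The closed part is then $\e_{d+1}$, and taking $X=0$ gives the open part.

Let $b(x,v)=\sum\dim\p_d(k,m)\,x^kv^m/(k!\,m!)$. Suspensions do not change the dimensions of multilinear components. By the Poincar\'e--Birkhoff--Witt theorem, $b$ is therefore the generating series of each of $B$, $C(\g)$ and the tensor algebra $T(\mathfrak n)$. Now \eqref{E:rec} gives $b=1/(1-v-xb)$. Thus $(1-v)b$ is the Catalan series in the variable $x/(1-v)^2$, and
$$b=\sum_{k\geq0}\frac{(2k)!}{k!\,(k+1)!}\,\frac{x^k}{(1-v)^{2k+1}}=\sum_{k,m\geq0}\frac{(2k+m)!}{(k+1)!}\,\frac{x^kv^m}{k!\,m!}.\qedhere$$
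\end{proof}

The case $m=0$ of the next proposition is closely related to the computation of the homology of the twisted pre-Lie operad by Dotsenko and Khoroshkin \cite{DK}.

\begin{prop}\label{P:homology}
The map $\e_{d+1}(k)\otimes\e_d(m)\to\p_d(k,m)$, $q\otimes\mu\mapsto f_0(q)\,\mu$, is a quasi-isomorphism.
\end{prop}

\begin{proof}
Make the tensor algebra $T(Y)$ a Hopf algebra with $Y$ primitive. Since $Y$ acts on $C(\g)$ by coderivations commuting with the differential, the map
$$\Psi:T(Y)\otimes C(\Lie(U))\longrightarrow C(\g),\qquad w\otimes c\longmapsto w\cdot c,$$
is a morphism of dg coalgebras. Let $\Psi_k$ be its component with $k$ factors $Y$.

We first show that $\Psi$ is a quasi-isomorphism. The map $\Psi_0$ is the identity. By \eqref{E:rec}, the target of the projection $\pi$ of \eqref{E:quillen} is $sU\oplus(Y\otimes C(\g))$, and $\pi(y\cdot c)=y\otimes c$. Since $\pi$ and the action of $Y$ are chain maps, this formula shows that $Y\otimes C(\g)$ carries the differential of $C(\g)$. It also gives
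$$\pi\Psi_k={\rm id}_Y\otimes\Psi_{k-1}\qquad\text{for }k\geq1.$$
As $\pi$ is a quasi-isomorphism in positive weights, so is each $\Psi_k$, by induction.

Both coalgebras are cofree, the source by the Poincar\'e--Birkhoff--Witt theorem. On primitives, $\Psi$ induces the map
$$\psi:\Lie(Y)\oplus s\Lie(U)\longrightarrow s\g$$
which is $\ell\mapsto\ell\cdot1$ on the first summand and the inclusion on the second. The associated graded of $\Psi$ for the coradical filtrations is $\Sym(\psi)$, and these filtrations are finite in each weight.

Suppose that $\psi$ is a quasi-isomorphism in weights less than $n$. The primitives have positive weight, so $\Sym^r(\psi)$ is a quasi-isomorphism in weight $n$ for all $r\geq2$. Hence $\Psi$ induces a quasi-isomorphism in weight $n$ on the quotients by the primitives. By the five lemma, $\psi$ is a quasi-isomorphism in weight $n$. By induction, it is one in every weight.

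Up to suspension, $\ell\cdot1$ is $f_0(\ell)$. Since $f_0$ is multiplicative, the quasi-isomorphism $\Sym(s^{-d}\psi)$ is the map
$$\e_{d+1}(X)\otimes\e_d(V)\longrightarrow\Sym(s^{1-d}\g),\qquad a\otimes b\longmapsto f_0(a)\,b.$$
Its multilinear components are the maps of the statement.
\end{proof}

\subsection{The operad $\p_d$ is a model for $\SC_{d+1}$}

\begin{proof}[Proof of Theorem \ref{T:C}]
The dimensions are given by Lemma \ref{L:freep}. The operation $\alpha(a,b)=f_0(a)b$ is a group-like cycle of degree $0$. By Proposition \ref{P:homology}, $\p_d$ is a twisted product of $\e_{d+1}$ by $\e_d$ in $\cR$.

By Lemma \ref{L:freep}, the vertices of its $2$-cube have the following bases:
$$\begin{array}{c|llll}
(\op,\op)& bb'&\{b,b'\}&&\\
(\cl,\op)& f_0(a)b'&\{f_0(a),b'\}&f_1(a;b')&\\
(\op,\cl)& bf_0(a')&\{b,f_0(a')\}&&f_1(a';b)\\
(\cl,\cl)& f_0(a)f_0(a')&\{f_0(a),f_0(a')\}&f_1(a;f_0(a'))&f_1(a';f_0(a)).
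\end{array}$$
The maps substitute $f_0(a)$ for $b$ and $f_0(a')$ for $b'$. The square is a pushout of complexes along injections, so it is homotopy cocartesian. Hence $\lambda_{\p_d}\neq0$.

If $\e_d$ is a model for $E_d$, Theorem \ref{T:B}(ii) now shows that $\p_d$ is a model for $\SC_{d+1}$. Its closed part $\e_{d+1}$ is then a model for $E_{d+1}$. The theorem follows by induction on $d$, starting from Theorem \ref{T:formal}.
\end{proof}

The induction recovers the rational formality of $E_d$ for $d\geq3$ from the case $d=2$, without integrals. Discarding the appropriate components of $\p_d$ gives finite dimensional models for the non-unital version of $\SC_{d+1}$ and for Voronov's version.

We give no closed formula for $d=1$. By Theorem \ref{T:A}, a model for $\SC_2$ with closed part $\e_2$ determines a rational equivalence $E_2\to|\e_2|$, and the homotopy classes of such maps are the Drinfeld associators \cite{Fre}.

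\section{On the higher Hochschild complex}

In this last section we prove Theorem \ref{T:D}. We work in the derived $\infty$-category of a field of characteristic zero.

\subsection{On the center}
By Corollary \ref{C:add}, an $\SC_{d+1}$-algebra $(A,B)$ is a left module in $E_d$-algebras. Let $\Mod_B$ be the $\infty$-category of operadic modules over the $E_d$-algebra $B$. We use the following result.

\begin{thm}[Lurie {\cite[5.3.1.8, 5.3.1.15, 5.3.1.30]{HA}}]\label{T:center}
The $\infty$-category of $\SC_{d+1}$-algebras with open part $B$ has a final object $(\mathfrak Z(B),B)$. For every complex $X$, the action $\mathfrak Z(B)\otimes B\to B$ induces an equivalence
$$\Map(X,\mathfrak Z(B))\longrightarrow\Map_{\Mod_B}(X\otimes B,B).$$
\end{thm}

The $E_{d+1}$-algebra $\mathfrak Z(B)$ is the center of $B$. By Theorem \ref{T:C} and the rectification of algebras and modules \cite{Hin}, we identify $\SC_{d+1}$-algebras with dg $\p_d$-algebras up to quasi-isomorphism. This identification is compatible with the closed and open parts.

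\subsection{The center is the algebra of polyvector fields}

\begin{proof}[Proof of Theorem \ref{T:D}]
The identity of $\Pol(B)$ makes $(\Pol(B),B)$ a $\p_d$-algebra. By finality there is a morphism $(\Pol(B),B)\to(\mathfrak Z(B),B)$. Its closed part $\zeta$ is a morphism of $E_{d+1}$-algebras. We must show that $\zeta$ is an equivalence of complexes.

Let $F$ be the left adjoint of Lemma \ref{L:free}, and let $X$ be a complex. Give $X$ weight one and $B$ weight zero. The open part of $F(\Free_{E_{d+1}}(X),B)$ is then a weight graded $E_d$-algebra, equal to $B$ in weight zero. Let $W(X)\in\Mod_B$ be its part of weight one. For any $\SC_{d+1}$-algebra $(A,B)$, a map $X\to A$ induces a morphism $F(\Free_{E_{d+1}}(X),B)\to(A,B)$. Restricting it to $W(X)$ gives a map
$$\rho_A:\Map(X,A)\longrightarrow\Map_{\Mod_B}(W(X),B),$$
natural in $A$. It suffices to show that $\rho_A$ is an equivalence for every $X$, both for $A=\mathfrak Z(B)$ and for $A=\Pol(B)$. We do this by computing $W(X)$ in two ways.

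By Lemma \ref{L:free}, the open part of $F(\Free_{E_{d+1}}(X),B)$ is the tensor product $\Free_{E_{d+1}}(X)\otimes B$. Hence $W(X)\simeq X\otimes B$, and $\rho_A$ is induced by the action $A\otimes B\to B$. So $\rho_{\mathfrak Z(B)}$ is an equivalence by Theorem \ref{T:center}.

Now choose a cellular resolution $B'\to B$ of dg $\e_d$-algebras, and let $\mathcal U$ be the enveloping algebra of $B'$. The algebra $B'$ is also cellular as a commutative algebra, with the Lie words in the cells as generators, ordered by multidegree. In particular, $\Omega_{B'}$ is a cofibrant $B'$-module. The pair $(\e_{d+1}(X),B')$ is cofibrant, so $F$ can be computed on it strictly, with the operad $\p_d$.

The result in weight one is the $\mathcal U$-module generated by the symbols $f_j(x;b_1,\dots,b_j)$, with $x\in X$ and $b_i\in B'$, subject to being symmetric multiderivations. As a graded module,
$$W(X)=\mathcal U\otimes_{B'}\big(X\otimes\Sym_{B'}(s^d\Omega_{B'})\big).$$
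The differential preserves or lowers $j$. The quotients of the resulting increasing filtration are induced from cofibrant $B'$-modules, so $W(X)$ is a cofibrant $\mathcal U$-module. Hence $\rho_{\Pol(B)}$ is obtained by applying $\Map(X,-)$ to the restriction of multiderivations
$$\prod_{j\geq0}\Hom_B(\Sym^j_B(s^d\Omega_B),B)\longrightarrow\prod_{j\geq0}\Hom_{B'}(\Sym^j_{B'}(s^d\Omega_{B'}),B).$$

Since $B$ is cofibrant or smooth as a commutative algebra, $\Omega_B$ and $B\otimes_{B'}\Omega_{B'}$ are both cofibrant models of its cotangent complex. The natural map between them is thus a homotopy equivalence of $B$-modules, and so are its symmetric powers. The restriction map is therefore a quasi-isomorphism on each quotient of the filtration by $j$. This filtration is complete, so the restriction map is a quasi-isomorphism. This proves that $\zeta$ is an equivalence.

Finally, the equivalence $(E_d)_\QQ\simeq\e_d$ commutes with the maps to the final operad. A commutative algebra, regarded as an $E_d$-algebra, thus corresponds to the $\e_d$-algebra with zero bracket. If $B$ is a smooth commutative algebra, then $\Pol(B)$ has zero differential, and $\mathfrak Z(B)$ is formal.
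\end{proof}

\end{document}
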